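\documentclass{elsart}
\usepackage{amssymb,amsmath}
\def\R{\mathbb{R}}\def\C{\mathbb{C}}\def\Z{\mathbb{Z}}\def\Q{\mathbb{Q}}\def\A{\mathbb{A}}
\def\cI{\mathcal{I}}\def\cK{\mathcal{K}}\def\cG{\mathcal{G}}\def\cJ{\mathcal{J}}
\def\cW{\mathcal{W}}\def\cT{\mathcal{T}}\def\cX{\mathcal{X}}\def\cV{\mathcal{V}}
\def\cc{\mathfrak{c}}\def\eps{\varepsilon}
\def\re{\mathop{\rm Re}\nolimits}\def\tr{\mathop{\rm tr}\nolimits}
\def\hgt{\mathop{\rm ht}\nolimits}\def\diag{\mathop{\rm diag}\nolimits}
\def\Kl{\mathop{\rm Kl}\nolimits}

\begin{document}
\begin{frontmatter}
\title{Cancellation in additive twists\\ of $GL(4)$ cusp forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\lambda(m)$ be the coefficients of the standard $L$-function of a cuspidal automorphic representation of $GL(4)$ over $\Q$. We prove that
$\sum_{m\le N}\lambda(m)\exp(2\pi i m\alpha)\ll N^{1-\delta}$, uniformly in $\alpha\in\R$, with an absolute constant $\delta>0$. The result is unconditional. Such power savings were known for $GL(2)$, by Wilton, and for $GL(3)$, by Miller.

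The essential case is $\alpha=a/q$ with $N$ near $q^2$, where Voronoi summation returns the trivial bound. There we write the cube of the sum as a $GL(4)\times GL(3)$ period. We show that the Whittaker vectors modulo $q$ occurring in this period are nearly orthogonal to their translates, and we then amplify.

We give applications to Rankin--Selberg and symmetric cube coefficients, and to shifted convolution sums.
\end{abstract}
\end{frontmatter}

\section{Introduction; definitions and notation}

Wilton, in \cite{Wilton}, discovered that the normalized Fourier coefficients $\lambda(m)$ of a holomorphic cusp form correlate with no additive character: the sum
\begin{equation}\label{thesum}
\sum_{m\le N}\lambda(m)\exp(2\pi i m\alpha)
\end{equation}
is $O(N^{1/2+\eps})$, uniformly in $\alpha\in\R$. The same bound is conjectured for cusp forms on every $GL(n)$. Miller \cite{Miller} obtained $O(N^{3/4+\eps})$ for $GL(3,\Z)$, and Qi \cite{Qi} extended this to number fields. For $n\ge4$, the trivial bound $O(N)$ has been improved only by logarithmic factors \cite{JL,JLW}; see also the discussion in \cite[Section 2]{CS}.

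Here we obtain a power saving for $n=4$. Our Theorem \ref{mainthm} states that \eqref{thesum} is $O(N^{1-\delta})$, uniformly in $\alpha$, for every cuspidal automorphic representation of $GL(4)$ over $\Q$. The conductor and the archimedean component are arbitrary, and the Ramanujan conjecture is not assumed. The constant $\delta>0$ is absolute and effective, but small, and we do not compute it.

The difficulty is as follows. For $\alpha=a/q$, Voronoi summation bounds a smoothed form of \eqref{thesum} by about $q^{n/2}$. A typical $\alpha$ requires denominators $q$ of size $N^{1/2}$. This leads to the exponent $n/4$, which is trivial when $n=4$. We must therefore go beyond Voronoi summation, and do so with almost no control over the factorization of $q$.

We express the cube of the sum as an integral of a cusp form on $GL(4)$ against a superposition of Eisenstein series on $GL(3)$. This superposition may be regarded as taking values in the functions on flags modulo $q$. Our main observation is that the Gauss sums produced by the additive character force these values to lie very near small, explicit subspaces. Two such subspaces in general position are nearly orthogonal. We prove this in Section 2, construct the period in Section 3, amplify it in Section 4, and treat arbitrary $\alpha$ in Section 5.

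Amplification is due to Duke, Friedlander and Iwaniec \cite{DFI}, and in its geometric form to Iwaniec and Sarnak \cite{IS}. Fouvry, Kowalski and Michel \cite{FKM} applied it to non-multiplicative twists on $GL(2)$. From Nelson \cite{Nelson} we take the plan of amplifying a $GL(n)\times GL(n-1)$ Eisenstein period, and of bounding the off-diagonal terms by transversality. Our treatment of prime powers is in the spirit of \cite{HN}. The descent from rank four to rank three in Section 2 is a finite counterpart of the recursion for Whittaker functions of Ishii and Stade \cite{IshiiStade}, on which Stade and Trinh \cite{ST} based their study of $GL(4)$ Mellin transforms.

We now fix notation. Vectors are rows unless we say otherwise, and $e_1,e_2,\ldots$ is the standard basis. In $GL(m)$, let $U_m$ be the upper triangular unipotent group, and $P_m$ the group of matrices with last row $e_m$. For an additive character $\psi$, put $\psi(u)=\psi(u_{1,2}+\cdots+u_{m-1,m})$ for $u\in U_m$.

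Let $G=GL(4)$, with center $Z$, and embed $H=GL(3)$ in its upper left corner. Let $B$ be the upper triangular subgroup of $H$, with modular character $\delta_B(\diag(a_1,a_2,a_3))=|a_1/a_3|^2$. Each element of $P=P_4$ has the form $n(x)h$, where $h\in H$ and $n(x)$ is the identity matrix with the column $x$ placed above its last entry. Then $d_Pg=|\det h|^{-1}dx\,dh$ is a left Haar measure. We write $\A$ for the adeles of $\Q$, and $[H]=H(\Q)\backslash H(\A)$, and similarly for other groups. Groups of $\Z_p$-points, and $\Q\backslash\A$, have volume one. Let $\theta_1$ be the character of $\Q\backslash\A$ equal to $\exp(-2\pi ix)$ on $\R$.

Throughout, $\pi$ is a unitary cuspidal automorphic representation of $G(\A)$, of conductor $\cc$, and $L(s,\pi)=\sum\lambda(m)m^{-s}$. Implied constants may depend on $\pi$ and $\eps$. Exponents written $O(1)$ are bounded absolutely.

We will use the following known facts.

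(F1) By Rankin--Selberg theory, $\sum_{m\le x}|\lambda(m)|^2\ll x$. At every place, the exponents of $\pi$ and of its unitary twists have absolute value at most $1/2-1/17$ \cite{LRS,MS}.

(F2) On the Whittaker model of $\pi_p$, the integral $\|W\|^2=\int_{U_3\backslash H}|W(h)|^2dh$ defines a $G(\Q_p)$-invariant norm \cite{Bernstein}.

(F3) For $p\le\infty$, let $W_{s,p}$ be the normalized spherical $\bar\theta_1$-Whittaker function on $H(\Q_p)$ with parameter $s\in\C^3$. The $\theta_1$-Whittaker function $W_p^\circ$ of the newform of $\pi_p$ satisfies
\[
\int_{U_3\backslash H}W_p^\circ(h)W_{s,p}(h)\,dh=\prod_{i=1}^3L(\tfrac12+s_i,\pi_p)
\]
when $\re s_1\ge\re s_2\ge\re s_3$ are large. For $p<\infty$ see \cite{JPSS,Matringe}; in this case the newform is fixed by an open subgroup of $G(\Z_p)$ containing $P(\Z_p)$. For $p=\infty$ the formula is due to Stade \cite{Stade} in the spherical case, and to Humphries \cite{Humphries} in general.

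(F4) The function $W_s=W_{s,\infty}$ is entire in $s$. At $y=\diag(y_1y_2y_3,y_2y_3,y_3)$, with $y_j>0$, its expression as an integral of two Bessel functions \cite{Bump} gives, for every $A$,
\[
|W_s(y)|\le W_{\re s}(y),\qquad W_0(y)\ll_A\delta_B(y)^{1/2}(y_1y_2)^{-1/4}(1+y_1+y_2)^{-A}.
\]

\section{Whittaker vectors modulo $q$}

In this section $q$ has no prime factor below $100$, $R=\Z/q\Z$, and $\psi$ is a character of $R$ of order $q$.

Let $E$ be a free $R$-module of rank $m$. We view a basis $g=(g_1,\ldots,g_m)$ as the rows of a matrix, and attach to it the flag $[g]$ given by $\langle g_1\rangle\subset\langle g_1,g_2\rangle\subset\cdots$. Let $\cI(E)$ be the $L^2$ space of the set of flags, with counting measure. The group $GL(E)$ acts on it by $\tau(\gamma)f(x)=f(x\gamma)$. Define a unit vector $v_g\in\cI(E)$ by
\[
v_g([ug])=q^{-m(m-1)/4}\psi(u)\qquad(u\in U_m(R)),
\]
with $v_g=0$ on all other flags. Then
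\[
v_{ug}=\bar\psi(u)v_g,\qquad \tau(\gamma)v_g=v_{g\gamma^{-1}}.
\]
For $E=R^m$ we put $v=v_1$, so that $\tau(u)v=\psi(u)v$. (In a $p$-adic representation, such vectors are known as Howe vectors.)

\begin{lem}\label{basic}
{\rm(a)} Fix a primitive vector $e\in E$. As $g$ runs over bases with $g_m=e$, modulo $U_m(R)$, the vectors $v_g$ are orthonormal.

\noindent{\rm(b)} The $(U_m(R),\psi)$-eigenspace of $\cI(R^m)$ is $\C v$. Hence $v$ generates an irreducible representation.
\end{lem}

\begin{pf}
We may assume $q=p^k$. For (a), take $e=e_m$ and consider $W(g)=\langle\tau(g)v,v\rangle$ on $P_m(R)$. It satisfies $W(ugu')=\psi(uu')W(g)$. For $g\in GL(m-1,R)$, moving the last column of $U_m$ across $g$ shows that $W(g)=0$ unless $g\in P_{m-1}(R)$. Repeating this, we find that $W$ is supported on $U_m(R)$.

For (b), let $f$ be an eigenvector. If $x$ is not of the form $[u]$, then $x\equiv[wu]\pmod p$ for a permutation matrix $w\ne1$. Choose $i$ such that $wE_{i,i+1}w^{-1}$ is lower triangular, where $E_{i,i+1}$ is the elementary matrix. The element $1+p^{k-1}u^{-1}E_{i,i+1}u$ fixes $x$, and $\psi$ is nontrivial on it. So $f(x)=0$.\hfill$\Box$
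\end{pf}

Let $\cK_e$ be the span of the vectors in part (a). For a character $\omega$ of $R^\times$, define a unitary operator on $\cK_e$ by $D_\omega v_g=\omega(\det g)v_g$. Then
\begin{equation}\label{commute}
\tau(\gamma)D_\omega=\omega(\det\gamma)D_\omega\tau(\gamma)\qquad(e\gamma=e).
\end{equation}

In the next two lemmas, $q=p^k$. We write $\cK_e(\Delta,j)$ for the span of those $v_g\in\cK_e$ with $\det g\equiv\pm\Delta\pmod{p^j}$. These spaces are the joint eigenspaces of the $D_\omega$, for $\omega$ even and defined modulo $p^j$. Put $k'=k$ if $k\le7$, and $k'=k-1$ if $k\ge8$.

We first prove an estimate in rank three.

\begin{lem}\label{angle}
Let $e,e'\in R^3$ be primitive, and let $p^j=\gcd(e\wedge e',q)$. For $f\in\cK_e(\Delta,k')$ and $f'\in\cK_{e'}(\Delta',k')$, we have
\[
|\langle f,f'\rangle|\ll p^jq^{-1/32}\|f\|\,\|f'\|,
\]
with an absolute implied constant.
\end{lem}

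\begin{pf}
{\it The case $k=1$.} We may assume that $j=0$, and then that $e=e_3$ and $e'=e_2$. For $n=n_2e_2+n_3e_3$, let $\gamma_n$ send $e_1$ to $e_1+n$ and fix $e_2,e_3$. These matrices preserve both spaces. So we may suppose that $\tau(\gamma_n)$ multiplies both $f$ and $f'$ by $\psi(c_2n_2+c_3n_3)$. For $t\in R$, let $x_t$ be the flag $\langle e_1\rangle\subset\langle e_1,e_2+te_3\rangle$.

The $v_g$ with $g_3=e_3$ and $\det g=\Delta$ are indexed by the nonzero classes $g_2$ modulo $e_3$. For $g=(\Delta d^{-1}e_1,de_2,e_3)$, the vector $v_g$ is itself an eigenvector, with $(c_2,c_3)=(\Delta d^{-2},0)$, and $v_g(x_t)=p^{-3/2}\psi(dt)$. The remaining basis vectors are the translates, by the $\gamma_{n_2e_2}$, of those with $g=(-\Delta c_3^{-1}e_2,c_3e_1,e_3)$. They yield one unit eigenvector for each $(c_2,c_3)$ with $c_3\neq0$. Its value at $x_t$ is
\[
p^{-1/2}\sum_{n_2}\psi(-c_2n_2)v_g(x_t\gamma_{n_2e_2})
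=p^{-2}\sum_{n_2\ne0}\psi\Bigl(-\frac{\Delta}{c_3^2n_2}-(c_2+c_3t)n_2\Bigr).
\]
The same holds with $-\Delta$ in place of $\Delta$. Each eigenspace thus has dimension at most four, and we may take $f$ to be one of these unit vectors, and likewise $f'$.

Put $K(t)=p^{3/2}f(x_t)$, $K'(t)=p^{3/2}f'(x_t)$, and $\Kl(x)=p^{-1/2}\sum_{y\ne0}\psi(xy+1/y)$. For $t\ne0$ and some nonzero $A,A'$, we have
\[
K(t)=\begin{cases}\Kl(A(c_2+c_3t))&(c_3\ne0),\\ \psi(At)&(c_3=0),\end{cases}\qquad
K'(t)=\begin{cases}\Kl(A'(c_3+c_2/t))&(c_2\ne0),\\ \psi(A'/t)&(c_2=0).\end{cases}
\]
Since $\sum_{t\ne0}|K(t)|^2=p+O(1)$, the flags $x_t\gamma_n$ with $t\neq0$ carry all but $O(1/p)$ of $\|f\|^2$. The same is true of $f'$. Hence
\[
\langle f,f'\rangle=p^{-1}\sum_{t\ne0}K(t)\overline{K'(t)}+O(1/p).
\]
Both $K$ and $K'$ are trace functions of geometrically irreducible sheaves of weight zero and bounded conductor. The first sheaf is wildly ramified at $t=\infty$ and the second is not, so they are not geometrically isomorphic. By Deligne's theorem \cite{Deligne}, the sum over $t$ is $O(p^{1/2})$.

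{\it The case $k\ge2$.} Let $l=\lfloor k/2\rfloor$ and $R'=\Z/p^l\Z$. We may assume $j<l$. The group $1+p^{k-l}M_3(R)$ is abelian, so $f=\sum f_\xi$, where $\xi\in M_3(R')$ and
\[
\tau(1+p^{k-l}X)f_\xi=\psi(p^{k-l}\tr\xi X)f_\xi.
\]
If $f_\xi([g])\ne0$, this character is trivial on the stabilizer of $[g]$. Then $g\xi g^{-1}$ is strictly lower triangular, and $\xi$ has characteristic polynomial $x^3$.

Next, put $\Delta_e(\xi)=\det(e\xi^2,e\xi,e)$. If $(v_g)_\xi\ne0$, the equivariance of $v_g$ under $g^{-1}U_3g$ gives $g_3\xi\in g_2+R'g_3$ and $g_2\xi\in g_1+R'g_2+R'g_3$. So $\Delta_{g_3}(\xi)=\det g$. Consequently,
\begin{equation}\label{support}
f_\xi\ne0\ \Rightarrow\ \Delta_e(\xi)=\pm\Delta,\qquad f'_\xi\ne0\ \Rightarrow\ \Delta_{e'}(\xi)=\pm\Delta'.
\end{equation}

Let $\Xi$ be the set of $\xi$ with characteristic polynomial $x^3$ and with $\Delta_e(\xi)$ a unit. Two matrices define the same character on the subgroup $eX=0$ exactly when they differ by $ye$, for a column $y$. For $\xi\in\Xi$, the characteristic polynomial of $\xi+ye$ is
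\[
x^3-(ey)x^2-(e\xi y)x-e\xi^2y.
\]
So distinct elements of $\Xi$ give distinct characters of that subgroup. In particular, each $f_\xi$ lies in $\cK_e$.

For $\xi\in\Xi$ and $t\in R'$, define $\xi_t\in\Xi$ by
\[
e\ \longmapsto\ e(\xi-2t)\ \longmapsto\ e(\xi^2-t\xi+t^2)\ \longmapsto\ 0.
\]
On these three basis vectors, $\xi_t$ agrees with $\xi+t$ modulo $R'e$. Thus $\xi_t$ is the unique element of $\Xi$ of the form $\xi+t+ye$, and $\xi\mapsto\xi_t$ is an action of $R'$ on $\Xi$.

For each $t\in p^{k-k'}R'$, there is an even character $\omega$ modulo $p^{k'}$ with $\omega(1+p^{k-l}x)=\psi(p^{k-l}tx)$. As $D_\omega f$ is a multiple of $f$, equation \eqref{commute} gives
\begin{equation}\label{flow}
\|f_{\xi_t}\|=\|f_\xi\|\qquad(t\in p^{k-k'}R').
\end{equation}

Write $e'=e(b_0+b_1\xi+b_2\xi^2)$, so that $\gcd(b_1,b_2,p^l)=p^j$. In the basis $e,e\xi_t,e\xi_t^2$, the coefficient of $e$ in $e'$ is $b_0+2b_1t+b_2t^2$. Therefore
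\[
\Delta_{e'}(\xi_t)=\Delta_e(\xi)(b_0+2b_1t+b_2t^2)^3.
\]
By \eqref{support}, the condition $f'_{\xi_t}\ne0$ confines this quadratic to at most six classes modulo $p^l$. A polynomial of degree at most two, with a nonconstant coefficient of valuation $i$, takes a given value modulo $p^l$ with frequency $O(p^{-(l-i)/2})$. After the substitution $t\to p^{k-k'}t$, we may take $i\le j+2(k-k')$. So \eqref{flow} yields
\[
\sum_{\xi:\ f'_\xi\ne0}\|f_\xi\|^2\ll p^{-(l-2(k-k')-j)/2}\|f\|^2.
\]
Since $l-2(k-k')\ge k/8$, the Cauchy--Schwarz inequality completes the proof.\hfill$\Box$
\end{pf}

We now pass to rank four. Put $\cI=\cI(R^4)$ and $\cK=\cK_{e_4}$. The latter space has the orthonormal basis $v_h$, $h\in U_3(R)\backslash H(R)$. Define
\[
\cG=q^{-9/2}\sum_{h\in H(R)}\psi(\tr h)\tau(h^{-1}),\qquad
\mathsf g(\chi)=q^{-1/2}\sum_{x\in R^\times}\bar\chi(x)\psi(x).
\]
The operator $\cG$ is a matrix Gauss sum, as in \cite{Kondo}, and commutes with $H(R)$.

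For a triple $\chi=(\chi_1,\chi_2,\chi_3)$ of characters, let $\cK_\chi$ be the sum of the images of all $H(R)$-maps ${\rm Ind}_{B(R)}^{H(R)}\chi\to\cK$. By \eqref{commute}, $D_\omega\cK_\chi=\cK_{\chi\omega}$. Moreover,
\begin{equation}\label{gauss}
\cG=\mathsf g(\chi_1)\mathsf g(\chi_2)\mathsf g(\chi_3)\quad\hbox{on }\cK_\chi.
\end{equation}
Indeed, for $f$ in the induced representation, replace $h$ by $hu$ in $\sum_h\psi(\tr h)f(h^{-1}g)$ and average over $u\in U_3(R)$. Only $h\in B(R)$ survives, which gives \eqref{gauss}.

The spaces that will occur in our period are
\[
\cW(\Delta)=\cG\Bigl(\cK_{e_4}(\Delta,k)\cap\sum_\chi\cK_\chi\Bigr).
\]
To describe them, we sort flags by their first member $r$, a line in $R^4$. We also write $r$ for a generator of this line. Thus $\cI=\bigoplus_r\cI(R^4/r)$, and we denote the components of $w\in\cI$ by $w(r)$.

\begin{defn}
A subspace $\cT=\bigoplus_r\cT(r)$ of $\cI$ is {\it $e$-thin} if, whenever $\cT(r)\ne0$, the image $\bar e$ of $e$ in $R^4/r\cong R^3$ is primitive and $\cT(r)=\cK_{\bar e}(\Delta_r,k')$ for some $\Delta_r$.
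\end{defn}

This notion does not depend on the identifications $R^4/r\cong R^3$. If $\cT$ is $e$-thin, then $\tau(g^{-1})\cT$ is $eg$-thin.

\begin{lem}\label{thin}
For each $\Delta$ there is an $e_4$-thin space $\cT$ such that every $w\in\cW(\Delta)$ lies within $O(q^{-1/32}\|w\|)$ of $\cT$.
\end{lem}

\begin{pf}
For $h\in H(R)$ with rows $h_1,h_2,h_3$, let $r=\langle h_3-e_4\rangle$. Identify $R^4/r$ with $\langle e_1,e_2,e_3\rangle$, so that $\bar e_4=h_3$. Let $\cJ v_h$ be the element of $\cI$ supported over this one line, and equal there to the rank three vector $v_{(h_1,h_2,h_3)}$. By Lemma \ref{basic}(a), $\cJ\colon\cK\to\cI$ is an $H(R)$-equivariant isometry. The space $\cT=\cJ\cK_{e_4}(\Delta,k')$ is $e_4$-thin.

We claim that
\begin{equation}\label{project}
\cG f\hbox{ is the orthogonal projection of }\cJ f\hbox{ on }\cK\qquad(f\in\cK).
\end{equation}
By equivariance, it suffices to compare $\langle\cG v,v_h\rangle$ and $\langle\cJ v,v_h\rangle$. The first is
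\[
q^{-9/2}\sum_{u\in U_3(R)}\psi(\tr uh)\bar\psi(u)=
\begin{cases}q^{-3/2}\psi(\tr h)&\hbox{if }h_{21}=h_{32}=1,\ h_{31}=0,\\0&\hbox{otherwise.}\end{cases}
\]
For the second, the component of $v_h$ over $\langle e_3-e_4\rangle$ vanishes unless this line is generated by some $h_1+u_{12}h_2+u_{13}h_3+u_{14}e_4$. That happens exactly when $(h_2,h_3,e_3)$ is a basis of $R^3$, and the component is then $q^{-3/2}\psi(u_{12})v_{(h_2,h_3,e_3)}$. By Lemma \ref{basic}(a), it is orthogonal to $v_{(e_1,e_2,e_3)}$ unless the matrix $(h_2,h_3,e_3)$ lies in $U_3(R)$. This is the condition displayed above. When it holds, first coordinates give $u_{12}=-h_{11}$, and the inner product is $q^{-3/2}\psi(h_{11})\psi(h_{22}+h_{33})$. This proves \eqref{project}. In particular,
\begin{equation}\label{pyth}
\|\cJ f-\cG f\|^2=\|f\|^2-\|\cG f\|^2.
\end{equation}

Now let $f\in\cK_{e_4}(\Delta,k)\cap\sum\cK_\chi$. Suppose first that $k\le7$. For every even $\omega$ we have $\|\cG f\|=\|\cG D_\omega f\|$. The average of $D_\omega^{-1}\cG^*\cG D_\omega$ over even $\omega$ is self-adjoint, and acts on $\cK_\chi$ by the average of $\prod_i|\mathsf g(\chi_i\omega)|^2$. That average is at least $1-6/(p-1)$, because the product is $1$ when all the $\chi_i\omega$ are primitive. So \eqref{pyth} gives $\|\cJ f-\cG f\|\ll p^{-1/2}\|\cG f\|$, which suffices.

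If $k\ge8$, Gauss sums of imprimitive characters vanish. On $\sum\cK_\chi$, the operator $\cG^*\cG$ is then a projection, and it commutes with $D_\omega$ for $\omega$ modulo $p^{k-1}$. Hence $f_1=\cG^*\cG f$ lies in $\cK_{e_4}(\Delta,k-1)$. By \eqref{pyth}, $\cG f=\cG f_1=\cJ f_1\in\cT$.\hfill$\Box$
\end{pf}

For general $q$, the objects $\cI$, $\cK$, $\cK_\chi$ and $\cG$ are tensor products over the prime powers exactly dividing $q$, and \eqref{gauss} still holds. We define $\cW(\Delta)$ as the corresponding tensor product. A vector is {\it of type $e$} if it lies in $\tau(g^{-1})\cW(\Delta)$, for some $\Delta$ and some $g\in G(R)$ with last row $e$. We can now state the estimate for which this section was designed.

\begin{prop}\label{local}
If $w$ and $w'$ are of types $e$ and $e'$, and $D\ge1$, then
\[
\sum_{r:\ \gcd(r\wedge e\wedge e',\,q)\le D}|\langle w(r),w'(r)\rangle|\ll Dq^{-1/32+\eps}\|w\|\,\|w'\|.
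\]
\end{prop}

\begin{pf}
At each prime, decompose $w$ along the translated thin space of Lemma \ref{thin} and its orthogonal complement. This gives $w=\sum w_d$, where $d\mid q$, $(d,q/d)=1$, and $w_d$ lies in the complement exactly at the primes dividing $d$. Operator norms multiply under tensor products, so $\|w_d\|\ll q^\eps d^{-1/32}\|w\|$. Decompose $w'$ in the same way.

Lemma \ref{angle}, applied in $R^4/r$ at the primes not dividing $dd'$, gives
\[
|\langle w_d(r),w'_{d'}(r)\rangle|\ll Dq^\eps\,(q/{\rm lcm}(d,d'))^{-1/32}\|w_d(r)\|\,\|w'_{d'}(r)\|
\]
for the lines $r$ in question. Sum over $r$ by Cauchy--Schwarz, and then over $d$ and $d'$.\hfill$\Box$
\end{pf}

\section{The cube of an additive twist as a period}

Fix a nonzero $\Omega\in C_c^\infty(0,\infty)$, with Mellin transform $\widetilde\Omega$, and put
\[
V(x)=\frac1{2\pi i}\int_{\re s=0}\widetilde\Omega(s)L(\tfrac12+s,\pi_\infty)x^{-s}\,ds.
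\]
Then $V\ne0$, and $x^jV^{(j)}(x)\ll_{j,A}(1+x)^{-A}$ by (F1). In this section and the next we study
\[
S^*=\sum_{(m,q)=1}\frac{\lambda(m)}{\sqrt m}\cos\Bigl(\frac{2\pi am}q\Bigr)V\Bigl(\frac mN\Bigr).
\]
We assume that $q$ is large, and that for a small absolute $\eta>0$, to be chosen later,
\begin{equation}\label{standing}
(a,q)=1,\qquad p\mid q\Rightarrow p>100\cc,\qquad q^2/L\le N\le q^2L,\qquad L=q^\eta.
\end{equation}

A subscript $q$ refers to the places dividing $q$, and a superscript $(q)$ to the others. Let $H(q)$ be the kernel of $H(\Z_q)\to H(R)$. Put $\theta(x)=\theta_1(x/q)$. On $\Z_q$ this induces the character $\psi(x)=\exp(2\pi ix/q)$ of $R$. Left translation by
\[
t=\diag(q^{-3},q^{-2},q^{-1},1)
\]
turns $\theta_1$-Whittaker functions into $\theta$-Whittaker functions. We note that
\[
\delta_B(t_\infty)=q^{-4},\qquad\delta_B(t_q)=q^4,\qquad
\nu:=\frac{|U_3(R)|}{|H(R)|}=q^{-6+o(1)},\qquad\dim\cI=q^{6+o(1)}.
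\]

We first choose the cusp form. Since $\pi_q$ is an unramified principal series, its vectors of principal level $q$ form a copy of $\cI$. By Lemma \ref{basic}(b), the representation $\cV$ generated by $v$ is irreducible. It therefore embeds isometrically in $\pi_q$, where we give the spherical vector norm one. Extend the embedding by zero on $\cV^\perp$.

Let $\phi\in\pi$ be a pure tensor that does not depend on $q$ and is the newform at every finite place. For $w\in\cI$, let $\phi_w$ be obtained from $\phi$ by replacing its component at $q$ with the image of $w$. Let $W_w$ be the corresponding local $\theta_1$-Whittaker function.

By (F1) and (F2), $\|W_v\|=\|W_q^\circ\|=q^{o(1)}$. The argument of Lemma \ref{basic}(a), carried out over $\Q_q$, shows that $h\mapsto W_v(th)$ is supported on $U_3(\Q_q)H(q)$. Computing its norm gives $\nu|W_v(t)|^2=q^4\|W_v\|^2$, so that
\begin{equation}\label{Wvt}
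|W_v(t)|=q^{5+o(1)}.
\end{equation}

Next we choose the Eisenstein series. Let $\chi_1,\chi_2,\chi_3$ be even Dirichlet characters modulo $q$. We view $\chi_i$ as the idele class character with value $\chi_i(p)$ on a uniformizer at $p\nmid q$. Its restriction to $\Z_q^\times$ is then $\bar\chi_i$. Let $\re s=(A+4,A+2,A)$, with $A$ large.

In the representation induced from the $\chi_i|\cdot|^{s_i}$, take a section that is spherical away from $q$. At $q$, let it be the function on $H(R)$ supported on $B(R)w_0U_3(R)$, with value $\bar\psi(u)$ at $w_0u$; here $w_0$ is the long Weyl element. The Jacquet integral of this function is $1$ on $H(q)$. Let $E_{\chi,s}$ be the resulting Eisenstein series, which converges absolutely. We scale it so that its $\bar\theta$-Whittaker function is
\[
W_s(th_\infty)\prod_{p\nmid q}W_{\chi,s,p}(h_p)\qquad(h_q\in H(q)),
\]
where $W_{\chi,s,p}$ is spherical with value $1$ at the identity. For even $\omega$ and $z\in\C$, the construction gives
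\begin{equation}\label{twist}
E_{\chi\omega,\,s+(z,z,z)}(h)=\omega(\det h)\,(q^{-6}|\det h|)^zE_{\chi,s}(h).
\end{equation}

Let $c(\chi_i)=q^{1/2}\mathsf g(\chi_i)\chi_i(a)/\varphi(q)$. Summing over even characters, we have $\sum c(\chi_i)\chi_i(m)=\cos(2\pi am/q)$ for $(m,q)=1$. Define
\[
E(h)=\sum_{\chi}\frac{c(\chi_1)c(\chi_2)c(\chi_3)}{(2\pi i)^3}\int E_{\chi,s}(h)\prod_{i=1}^3\widetilde\Omega(s_i)N^{s_i}\,ds.
\]
This function has moderate growth. Integrating first in the direction $(z,z,z)$, and using \eqref{twist} and the compact support of $\Omega$, we find that
\begin{equation}\label{detsupport}
E(h)\ne0\quad\Rightarrow\quad|\det h|\asymp q^6/N^3.
\end{equation}
We also need its vector-valued form
\[
\Psi(h)=\int_{H(\Z_q)}E(hk)\,\tau(k)v\,dk\in\cK.
\]
Since $E(hu)=\bar\psi(u)E(h)$ for $u\in U_3(\Z_q)$, Lemma \ref{basic}(a) gives
\begin{equation}\label{Psinorm}
\|\Psi(h)\|^2=\nu\int_{H(\Z_q)}|E(hk)|^2dk.
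\end{equation}

\begin{prop}\label{period}
{\rm(a)} If $\phi^\circ\in\pi$ is the newform at all places, then
\[
\Bigl|\int_{[H]}E(h)\phi^\circ_v(h)\,dh\Bigr|=q^{-5+o(1)}|S^*|^3.
\]
{\rm(b)} For every $h\in H(\A)$, there is a $\Delta$ with $\Psi(h)\in\cW(\Delta)$.
\end{prop}

\begin{pf}
Unfold the Rankin--Selberg integral of $\phi_v^\circ$ against $E_{\chi,s}$. The factor at $q$ is $\nu W_v(t)$. By (F3), the other places contribute
\[
q^{-4}\prod_{i=1}^3\Bigl(L(\tfrac12+s_i,\pi_\infty)\sum_{(m,q)=1}\lambda(m)\chi_i(m)m^{-1/2-s_i}\Bigr).
\]
Summing over $\chi$ and integrating over $s$ gives $\nu W_v(t)q^{-4}(S^*)^3$. Part (a) follows from \eqref{Wvt}.

For (b), the function $k\mapsto E_{\chi,s}(hk)$ is a matrix coefficient of ${\rm Ind}_{B(R)}^{H(R)}\bar\chi$. Its integral against $\tau(k)v$ therefore lies in an image of the dual representation, and so in $\cK_\chi$. Let $E_0$ and $\Psi_0$ be defined like $E$ and $\Psi$, but with the factors $\mathsf g(\chi_i)$ omitted. By \eqref{gauss}, $\Psi(h)=\cG\Psi_0(h)$.

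Replacing $\chi$ by $\chi\omega$ and using \eqref{twist}, we get $E_0(h)=\omega(a)^3\omega(\det h)E_0(h)$ for all even $\omega$. Here $\omega(a)$ is the value of the Dirichlet character. So for fixed $h$, the elements $k$ with $E_0(hk)\ne0$ all have the same determinant modulo $q$, up to sign. This proves (b).\hfill$\Box$
\end{pf}

The rest of this section concerns the sizes of the two factors in the period. Define $F\colon G(\A)\to\cV$ by $\phi_w(g)=\langle w,F(g)\rangle$. Then $F(gk)=\tau(k)^{-1}F(g)$ for $k\in G(\Z_q)$.

Let $\mathcal D$ be a fundamental domain for $G(\Z)$ in $\{g\in G(\R):|\det g|=1\}$, contained in a Siegel set, and put $\cX=\mathcal D\times\prod_{p\nmid q}G(\Z_p)$. A right $G(\Z_q)$-invariant function on $Z(\A)G(\Q)\backslash G(\A)$ may be integrated over $\cX$. In particular,
\begin{equation}\label{Fnorm}
\int_\cX\|F(g)\|^2dg\ll\dim\cV\ll q^{6+\eps}.
\end{equation}
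For $g\in\cX$, let $\mathcal N(g,X)$ count the nonzero vectors of length at most $X$ in $\Z^4g_\infty$. Let $\hgt(g)$ be the reciprocal of the least such length, extended to a function on $Z(\A)G(\Q)\backslash G(\A)/G(\widehat\Z)$. For $d\mid q$ and a primitive integral column $y$, let $Q_{d,y}$ be the projection of $\cI$ onto the components over the lines $r$ with $ry\equiv0\pmod d$.

\begin{lem}\label{RS}
For all $X>0$, we have
\begin{align}
\int_\cX\mathcal N(g,X)\|F(g)\|^2dg&\ll q^{6+\eps}X^{4+\eps},\label{RSa}\\
\int_\cX\ \sum_{y:\ |g_\infty^{-1}y|\le X}\|Q_{d,y}F(g)\|^2dg&\ll d^{-1}q^{6+\eps}X^{4+\eps}.\label{RSb}
\end{align}
\end{lem}

\begin{pf}
Let $K=O(4)\times\prod_{p\nmid q}G(\Z_p)$. For a unit vector $w\in\cI$, we claim that
\begin{equation}\label{onevector}
\int_K\int_{[P]}|\phi_w(gk)|^2|\det g|^{1+\eps}\,d_Pg\,dk\ll q^{7\eps}.
\end{equation}
By the Whittaker expansion, the inner integral is an Euler product of integrals $\int_{U_3\backslash H}|W(hk)|^2|\det h|^\eps dh$. With $\phi$ in place of $\phi_w$, the left side of \eqref{onevector} is a convergent Rankin--Selberg integral, independent of $q$, whose factor at $q$ is at least $1$. Only that factor changes when we pass to $\phi_w$. Since $w$ has principal level $q$, the function $W_w(th)$ vanishes unless $|\det h|_q\le1$. So the new factor is at most $q^{6\eps}\|W_w\|^2$, which proves the claim.

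Now majorize $\mathcal N(g,X)$ by $\sum_{e\neq0}(X/|eg_\infty|)^{4+4\eps}$, and unfold this Eisenstein series. The result is $O(X^{4+4\eps})$ times the sum of the integrals \eqref{onevector} over an orthonormal basis of $\cI$. This gives \eqref{RSa}.

For \eqref{RSb}, we have $\tau(\gamma)^{-1}Q_{d,y}\tau(\gamma)=Q_{d,\gamma^{-1}y}$ for $\gamma\in G(\Z)$. So we may unfold in the same way to the stabilizer of the column $y_0={}^te_4$. The analogue of \eqref{onevector} for this group follows on applying $g\mapsto{}^tg^{-1}$. This time $w$ runs over an orthonormal basis of the range of $Q_{d,y_0}$, which has dimension $O(q^{6+\eps}/d)$.\hfill$\Box$
\end{pf}

We measure $E$ by spreading it over $P$. For $b\in C_c^\infty(\R^3)$, let $b_\A$ be the function on columns $x\in\R^3\times\widehat\Z^3$ given by $b(x_\infty)\bar\psi(x_3\bmod q)$, extended by zero to $\A^3$. Define a function on $[P]$ by
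\[
\Theta_b(n(x)h)=E(h)\sum_{z\in\Q^3}b_\A(h^{-1}(x+z)).
\]

We also introduce the amplifier. For a prime $\ell\nmid\cc$, the product of the Satake parameters has modulus one, and is a fixed polynomial without constant term in $\lambda(\ell),\ldots,\lambda(\ell^4)$. So $|\lambda(\ell^j)|\gg1$ for some $1\le j\le4$. Let $T_\ell$ be the Hecke operator with eigenvalue $\lambda(\ell^j)$, multiplied by a constant of modulus one so that this eigenvalue becomes positive. Put $T=\sum T_\ell$, summed over the primes $L\le\ell\le2L$ not dividing $q\cc$. It acts on each $\phi_w$ by a scalar
\begin{equation}\label{amp}
\mathcal A\gg L/\log L.
\end{equation}

Since $G(\Q_\ell)=Z(\Q_\ell)P(\Q_\ell)G(\Z_\ell)$, we may extend $\Theta_b$ at each such $\ell$ to a spherical function on $G(\Q_\ell)$, with central character inverse to that of $\pi$. The transpose $T'$ of $T$ then acts on $\Theta_b$.

\begin{lem}\label{Enorm}
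{\rm(a)} In $L^2([P],d_Pg)$, we have $\|T'\Theta_b\|\ll_bL^{1/2}q^{-2+\eps}$.

\noindent{\rm(b)} For $Y\ge L$, we have
\[
\int_{h\in[H],\ \hgt(h)\le Y}\|\Psi(h)\|\,dh\ll Y^{O(1)}q^{-5+\eps}.
\]
\end{lem}

\begin{pf}
Let $\Theta$ be $\Theta_b$ or $T'\Theta_b$. It is right $H(q)$-invariant, and transforms on the right under $U_4(\Z_q)$ by $\bar\psi$. Expand it in a Fourier series along the last column. The constant term vanishes, since it would also be right $n(\Z_q^3)$-invariant. The other terms are translates of the $\bar\theta$-coefficient, and equivariance confines that coefficient to $h_q\in P_3(\Q_q)H(q)$. We may therefore repeat the argument with $P_3$, and then with $P_2$. Thus $\Theta$ has no degenerate terms, its Whittaker function $W_\Theta$ is supported at $q$ on $U_3(\Q_q)H(q)$, and Parseval's identity reads
\begin{equation}\label{parseval}
\|\Theta\|^2=\int_{U_3(\A)\backslash H(\A)}|W_\Theta(h)|^2|\det h|^{-1}dh.
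\end{equation}

Take $h_q=1$ and $h_\infty=t^{-1}yk$, with $y$ as in (F4) and $k\in O(3)$. At the other places take $h=M=\diag(m_1m_2m_3,m_2m_3,m_3)$. The function $W_\Theta$ vanishes unless the $m_i$ are integral, and we may take them positive and prime to $q$. Put
\[
\mathsf W_\Theta(M,y)=\sup_k|W_\Theta(h)|\,|\det h|^{-1/2}\delta_B(h)^{-1/2}.
\]
Then \eqref{parseval} is $O\bigl(\nu\sum_M\int\mathsf W_\Theta(M,y)^2\prod_jdy_j/y_j\bigr)$.

Unfolding the sum over $z$, we find
\[
W_{\Theta_b}(h)=|\det h|\,\widehat b(e_3yk)\,\frac{\delta_B(M)^{1/2}}{(2\pi i)^3}\int W_s(y)C_s(M)\prod_i\widetilde\Omega(s_i)N^{s_i}\,ds.
\]
By the formula of Shintani and Casselman--Shalika, $C_s(M)$ is the sum over $\chi$ of $\prod_ic(\chi_i)$ times a product of Schur polynomials in the $\chi_i(p)p^{-s_i}$. Each monomial of that product contributes $\prod_i\cos(2\pi an_i/q)n_i^{-s_i}$, for some $n_i$ prime to $q$. There are $O((\det M)^\eps)$ monomials, counted with multiplicity. So $C_s(M)\ll(\det M)^\eps$ on $\re s=0$, and we move the contours there.

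We have $\delta_B(h)=q^4\delta_B(y)\delta_B(M)$. Also, by \eqref{detsupport}, we may assume $|\det h|\asymp q^6/N^3$, that is, $\det M\asymp N^3\det y$. With (F4), this gives
\begin{equation}\label{majorant}
\mathsf W_{\Theta_b}(M,y)\ll\mathcal S(b)\,qN^{6\eps}\mu(M)\prod_{j=1}^3\min(y_j,y_j^{-1})^{1/4},
\end{equation}
where $\mu(M)=(\det M)^{-1/2-\eps}$ and $\mathcal S(b)=\sum_{|\beta|\le4}\|\partial^\beta b\|_1$. As $\mu$ is square summable,
\begin{equation}\label{unamp}
\|\Theta_b\|\ll\mathcal S(b)q^{-2+\eps}.
\end{equation}

The $\ell$-part of $M$ indexes an irreducible representation of $SL(4,\C)$. In our normalization, $T_\ell'$ acts on it by Pieri's rule, up to factors of modulus one. So $\mathsf W_{T'\Theta_b}\le\sum_\ell A_\ell\mathsf W_{\Theta_b}$, where $A_\ell$ is the matrix of tensoring with ${\rm Sym}^j\C^4$ or its dual. This matrix has nonnegative entries and norm at most $35$, and its diagonal entry at the trivial representation is zero.

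Now $\mu=\bigotimes\mu_p$, and $\mu_\ell$ is within $O(\ell^{-1/2})$ of the basis vector of the trivial representation. Hence $\langle A_\ell\mu_\ell,\mu_\ell\rangle\ll\ell^{-1/2}$, and $\langle A_\ell\mu,A_{\ell'}\mu\rangle\ll L^{-1}$ for $\ell\ne\ell'$. So $\|\sum A_\ell\mu\|^2\ll L$, and (a) follows from \eqref{majorant}.

For (b), take $h\in H(\R)H(\widehat\Z)$ satisfying \eqref{detsupport} and $\hgt(h)\le Y$. The successive minima of $\Z^3h_\infty$, and therefore those of its dual $h_\infty^{-1}\Z^3$, are of size $Y^{O(1)}$. Choose $b$ to be a bump function supported in a ball of radius $Y^{-C}$, with $C$ large and absolute. Then at most one $z$ contributes to $\Theta_b(n(x)h)$, so that
\[
\int_{(\Q\backslash\A)^3}|\Theta_b(n(x)h)|^2dx=|\det h|\,\|b\|_2^2\,|E(h)|^2.
\]
By \eqref{unamp} and \eqref{Psinorm}, the integral of $\|\Psi\|^2$ over $\hgt(h)\le Y$ is $O(Y^{O(1)}q^{-10+\eps})$. The region \eqref{detsupport} has bounded volume, and (b) follows.\hfill$\Box$
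\end{pf}

\begin{rem}{\rm
The bounds $q^{-5}$ for $\Psi$ and $q^3$ for $F$ correspond, by Proposition \ref{period}(a), to $S^*\ll q^{1+\eps}$. This is the trivial bound when $N=q^2$. So nothing has been lost in passing to the period.}
\end{rem}

\section{The case where $N$ is near $q^2$}

We now combine Proposition \ref{local} with the estimates just obtained.

\begin{prop}\label{critical}
There is an absolute $\eta>0$ such that, under the conditions \eqref{standing}, we have $S^*\ll q^{1-\eta/7}$.
\end{prop}

\begin{pf}
By the theorem of Dixmier and Malliavin \cite{DM}, a smooth vector in a Fr\'echet representation of a Lie group is a finite sum of convolutions of smooth vectors with compactly supported smooth functions. Apply this to $n(\R^3)$, and then to $G(\R)$. We obtain $\phi^\circ$ as a finite sum of terms $\pi(b)\pi(f)\phi$, independent of $q$. Here $\phi$ is as in Section 3, $b\in C_c^\infty(\R^3)$, and $f$ is the product of an element of $C_c^\infty(G(\R))$ with the normalized characteristic functions of the open subgroups in (F3), for $p\mid\cc$.

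So $\mathcal A\int_{[H]}E\phi_v^\circ$ is a sum of $O(1)$ integrals
\begin{align}
J&=\int_{[P]}T'\Theta_b(g)\int f(g')\langle v,F(gg')\rangle\,dg'\,d_Pg\label{Jone}\\
&=\int_{[H]}\int_{G(\A^{(q)})}f^\sharp(g')\langle\Psi(h),F(hg')\rangle\,dg'\,dh,\label{Jtwo}
\end{align}
where $f^\sharp=b*f*T$. The second form follows from the first by unfolding $\Theta_b$ and averaging over $H(\Z_q)$. It converges absolutely, by \eqref{detsupport} and the rapid decay of cusp forms. We will show that
\begin{equation}\label{goal}
J\ll q^{-2+\eps}\bigl(L^{1/2}+L^{O(1)}q^{-1/128}\bigr).
\end{equation}

{\it A Poincar\'e series.} The equality of \eqref{Jone} and \eqref{Jtwo} uses left invariance of $F$ only under $P(\Q)$. It thus holds for all test functions $F$ on $P(\Q)\backslash G(\A)$ with the same behavior under $Z(\A)$ and under $G(\Z_p)$, $p\nmid\cc$. We write this linear form as
\[
J=\int_{Z(\A)P(\Q)\backslash G(\A)}\langle\Phi(g),F(g)\rangle\,dg.
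\]
By Lemma \ref{basic}(a), $\int_{P(\Z_q)}|\langle\tau(k)v,w\rangle|^2dk\le\nu\|w\|^2$ for all $w\in\cI$. Applying Cauchy--Schwarz to \eqref{Jone}, we get $J\ll\nu^{1/2}\|T'\Theta_b\|\,\|F\|$ for all test functions. By duality and Lemma \ref{Enorm}(a),
\begin{equation}\label{Phinorm}
\|\Phi\|\ll L^{1/2}q^{-5+\eps}.
\end{equation}

Let $e$ run over the primitive vectors of $\Z^4$, up to sign. Choose $\gamma_e\in G(\Z)$ with last row $e$, and put $\Phi_e(g)=\Phi(\gamma_eg)$. For our automorphic $F$, we have
\[
J=\int_\cX\sum_e\langle\Phi_e(g),F(g)\rangle\,dg,\qquad\|\Phi\|^2=\int_\cX\sum_e\|\Phi_e(g)\|^2dg.
\]
Let $f^\flat$ be the integral of $f^\sharp$ over the center, against the central character. Folding \eqref{Jtwo} gives, for $g\in\cX$,
\begin{equation}\label{Phie}
\Phi_e(g)=\sum_{x\in\Q^3\cap\Z_q^3}\ \int_{H(\A^{(q)})}f^\flat(h^{-1}n(x)\gamma_eg)\,\tau(n(x)\gamma_e)^{-1}\Psi(h)\,dh.
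\end{equation}
We draw three conclusions from this formula.

First, by Proposition \ref{period}(b), every vector in the integrand is of type $e$.

Second, $\Phi_e(g)=0$ unless $|eg_\infty|\le L^2$. Indeed, $f^\sharp$ is supported in a fixed compact set at infinity, and on integral matrices of determinant at most $(2L)^4$ at the finite places. So \eqref{detsupport} gives $|eg_\infty|\ll L|\det h|^{-1/4}\ll L^{7/4}$.

Third, let $\Phi_e^+(g)$ be \eqref{Phie} with the integrand replaced by its norm. Then
\begin{equation}\label{mass}
\sum_e\Phi_e^+(g)\ll L^{O(1)}q^{-5+\eps}\qquad(\hgt(g)\le L^8).
\end{equation}
To see this, extend $|f^\flat|$ at $q$ by the characteristic function of $Z(\Q_q)G(\Z_q)$. The left side of \eqref{mass} is then
\[
\int_{[H]}\ \sum_{\gamma\in Z(\Q)\backslash G(\Q)}|f^\flat(h^{-1}\gamma g)|\,\|\Psi(h)\|\,dh.
\]
For a nonzero term, the lattice of $h$ is, up to scaling and bounded distortion, a sublattice of $\Z^4g_\infty$ of index $O(L^4)$. So $\hgt(h)\le L^{O(1)}$, and there are $L^{O(1)}$ terms, each of size at most $L^{O(1)}$. Now apply Lemma \ref{Enorm}(b).

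We split $J$ into three parts.

{\it The cusp.} Suppose $\hgt(g)>Y=L^8$, and put $X=L^2$. Let $\rho_1\le\cdots\le\rho_4$ be the successive minima of $\Z^4g_\infty$. We have $\rho_4\gg1$, and $\mathcal N(g,x)\asymp\prod_i(1+x/\rho_i)$ for $x\ge\rho_1$. Hence
\[
\mathcal N(g,X)\ll X^4Y^3\mathcal N(g,1/Y).
\]
By \eqref{RSa}, the integral of $\mathcal N(g,X)\|F(g)\|^2$ over this region is $O(q^{6+\eps}X^4/Y)=O(q^{6+\eps})$. By Cauchy--Schwarz and \eqref{Phinorm}, the region contributes $O(L^{1/2}q^{-2+\eps})$ to $J$.

{\it Exceptional lines.} Let $\cX_0$ be the part of $\cX$ where $\hgt(g)\le L^8$. There, the entries of $g_\infty^{\pm1}$ are at most $L^{O(1)}$. So only vectors with $|e|\le L^C$ occur, for an absolute $C$.

Call a line $r\subset R^4$ {\it exceptional} if $\gcd(ry,q)>q^{1/64}$ for some primitive integral column $y$ with $|y|\le L^{2C}$. Let $Q$ be the projection of $\cI$ onto the components over exceptional lines. Summing \eqref{RSb} over the divisors $d>q^{1/64}$ of $q$, we obtain
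\[
\int_{\cX_0}\|QF(g)\|^2dg\ll L^{O(1)}q^{6-1/64+\eps}.
\]
By Cauchy--Schwarz and \eqref{Phinorm}, the contribution of $QF$ on $\cX_0$ is $O(L^{O(1)}q^{-2-1/128+\eps})$.

{\it The remaining lines.} By \eqref{Fnorm}, what is left of $J$ is
\begin{equation}\label{rest}
\ll q^{3+\eps}\Bigl(\int_{\cX_0}\Bigl\|\sum_e(1-Q)\Phi_e(g)\Bigr\|^2dg\Bigr)^{1/2}.
\end{equation}
Expand the square. The diagonal terms contribute at most $\|\Phi\|^2\ll Lq^{-10+\eps}$.

If $e'\ne\pm e$, there is a primitive column $y$ with $ey=e'y=0$ and $|y|\le L^{2C}$. Contracting $r\wedge e\wedge e'$ with $y$ gives $(ry)\,e\wedge e'$, and $e\wedge e'$ is a nonzero integral vector of length at most $L^{2C}$. So for every line $r$ that is not exceptional,
\[
\gcd(r\wedge e\wedge e',q)\le L^{2C}q^{1/64}.
\]
We apply Proposition \ref{local} under the integrals \eqref{Phie}, and find
\[
|\langle(1-Q)\Phi_e(g),\Phi_{e'}(g)\rangle|\ll L^{2C}q^{-1/64+\eps}\,\Phi_e^+(g)\Phi^+_{e'}(g).
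\]
By \eqref{mass}, the off-diagonal terms in \eqref{rest} total $O(L^{O(1)}q^{-10-1/64+\eps})$. This proves \eqref{goal}.

Finally, Proposition \ref{period}(a), \eqref{amp} and \eqref{goal} give
\[
|S^*|^3\ll q^{3+\eps}\bigl(L^{-1/2}+L^{O(1)}q^{-1/128}\bigr).
\]
For a sufficiently small absolute $\eta$, the first term dominates, and the proposition follows.\hfill$\Box$
\end{pf}

\section{Uniform cancellation, and applications}

It remains to pass from rational to real frequencies. Put
\[
S(\alpha)=\sum_{m\ge1}\frac{\lambda(m)}{\sqrt m}\cos(2\pi m\alpha)V\Bigl(\frac mN\Bigr).
\]
Near rationals of small denominator, the following standard estimate is enough.

\begin{lem}\label{major}
If $\alpha=a/q+\beta$, then $S(\alpha)\ll N^\eps\bigl(q(1+N|\beta|)\bigr)^{1+\eps}$.
\end{lem}

\begin{pf}
Let $L_\chi(s)=\sum\lambda(m)\chi(m)m^{-s}$, for $\chi$ modulo $q\cc$. For $T\ge1$ we have
\begin{equation}\label{second}
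\sum_{\chi\bmod q\cc}\int_{-T}^T|L_\chi(\tfrac12+it)|^2dt\ll(qT)^{2+\eps}.
\end{equation}
Indeed, the twists have analytic conductor $O((qT)^4)$, so the approximate functional equation involves Dirichlet polynomials of length $(qT)^{2+\eps}$. By (F1), the primes dividing $q\cc$ cost a factor $q^\eps$. The mean value theorem for Dirichlet polynomials, with (F1), then gives \eqref{second}; see \cite[Chapters 5 and 9]{IK}.

Split $S(\alpha)$ smoothly into dyadic ranges $m\asymp N'$, and the cosine into two exponentials. Write $m=dm'$, with $d\mid(q\cc)^\infty$ and $(m',q\cc)=1$. By (F1), $\sum_d|\lambda(d)|d^{-1/2}\ll q^\eps$.

For fixed $d$, expand $\exp(\pm2\pi iadm'/q)=\sum_\chi c_\chi\chi(m')$, where $\sum|c_\chi|^2=1$. Write the smooth weight, including the factor $\exp(\pm2\pi i\beta m)$, as $\int c(t)m^{-it}dt$. By Plancherel's theorem, with $T=1+N'|\beta|$,
\[
\int|c(t)|^2(1+|t|/T)^8dt\ll(1+N'/N)^{-10}.
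\]
Cauchy--Schwarz and \eqref{second} bound the sum over $m'$ by $O((qT)^{1+\eps}(1+N'/N)^{-5})$. Summing over $d$ and $N'$ proves the lemma.\hfill$\Box$
\end{pf}

We arrive at our main result.

\begin{thm}\label{mainthm}
There is an absolute constant $0<\delta<1/2$ with the following property. Let $\pi$ be a unitary cuspidal automorphic representation of $GL(4)$ over $\Q$, with $L(s,\pi)=\sum\lambda(m)m^{-s}$. Then, for all $N\ge1$,
\[
\sup_{\alpha\in\R}\ \Bigl|\sum_{m\le N}\lambda(m)\exp(2\pi im\alpha)\Bigr|\ll_\pi N^{1-\delta}.
\]
\end{thm}

\begin{pf}
We first show that, for an absolute $\delta_1>0$,
\begin{equation}\label{smooth}
S(\alpha)\ll N^{1/2-\delta_1}\qquad(\alpha\in\R).
\end{equation}
Let $\kappa>0$ be a small absolute constant, and let $N$ be large. Consider the lattice
\[
\{(q,N(q\alpha-a)):a,q\in\Z\},
\]
of covolume $N$. If it has a nonzero vector of length at most $N^{1/2-\kappa}$, then that vector has $q\ne0$, and Lemma \ref{major} gives \eqref{smooth}.

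Otherwise, the lattice has a basis $b_1,b_2$ of vectors of length $O(N^{1/2+\kappa})$. Choose a lattice point $b_0$ within $O(N^{1/2+\kappa})$ of $(N^{1/2+3\kappa},0)$. The points $b_0+xb_1+yb_2$, with $1\le x,y\le N^\kappa$, all satisfy
\[
q\asymp N^{1/2+3\kappa},\qquad\alpha-a/q\ll N^{-1-\kappa}.
\]
The first coordinates of $b_1$ and $b_2$ are coprime. So the number of these points with $d\mid q$ is $N^{2\kappa}/d+O(N^\kappa+d)$. By the fundamental lemma of the sieve \cite[Chapter 6]{IK}, one of them has $q$ free of prime factors below $N^{c\kappa}$, for an absolute $c>0$.

Reduce this fraction $a/q$ to lowest terms. It still corresponds to a nonzero lattice vector, of slope $O(N^{-\kappa})$, so that
\[
N^{1/2-\kappa}\ll q\ll N^{1/2+3\kappa}.
\]
If $\kappa$ is small in terms of $\eta$, then \eqref{standing} holds, and Proposition \ref{critical} gives $S^*\ll N^{1/2-\kappa}$.

By (F1), $S(\alpha)-S(a/q)\ll N^{1/2-\kappa}$. Also, $q$ has $O(1)$ prime factors, and $\sum_{m\le x,\,p\mid m}|\lambda(m)|\ll xp^{-1/2}$ by Cauchy--Schwarz. Hence $S(a/q)-S^*\ll N^{1/2-c\kappa/2}$. This proves \eqref{smooth}.

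To remove the weight, choose $0<x_0<x_1$ such that $V$ has no zero in $[x_0,x_1]$. For an interval $I\subset[x_0N,x_1N]$, orthogonality gives
\[
\sum_{m\in I}\lambda(m)\exp(2\pi im\alpha)
=2\int_0^1S(\beta)\sum_{m\in I}\frac{\sqrt m}{V(m/N)}\exp(2\pi im(\alpha-\beta))\,d\beta.
\]
By partial summation, the inner sum has $L^1$ norm $O(N^{1/2}\log N)$. So the left side is $O(N^{1-\delta_1}\log N)$. Covering $[1,N]$ by a geometric sequence of such intervals proves the theorem, with any $\delta<\delta_1$.\hfill$\Box$
\end{pf}

We end with two consequences. The first concerns classical modular forms.

\begin{cor}
Let $f\ne g$ be normalized Hecke cusp forms for $SL(2,\Z)$, holomorphic or Maass. Then, uniformly in $\alpha$,
\begin{align*}
\sum_{m\le N}\lambda_f(m)\lambda_g(m)\exp(2\pi im\alpha)&\ll_{f,g}N^{1-\delta},\\
\sum_{m\le N}\lambda_{{\rm Sym}^3f}(m)\exp(2\pi im\alpha)&\ll_fN^{1-\delta}.
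\end{align*}
\end{cor}

\begin{pf}
Forms of level one are neither dihedral nor tetrahedral, and distinct ones are not twists of each other. So $f\boxtimes g$ and ${\rm Sym}^3f$ are cuspidal on $GL(4)$ \cite{Ram,KS}. Apply Theorem \ref{mainthm}, together with the identity $\lambda_f(m)\lambda_g(m)=\sum_{d^2\mid m}\mu(d)\lambda_{f\boxtimes g}(m/d^2)$, where $\mu$ is the M\"obius function.\hfill$\Box$
\end{pf}

\begin{cor}
Let $\pi'$ be a unitary cuspidal automorphic representation of any $GL(n)$ over $\Q$. For all but $O_{\pi,\pi'}(N^{1-\delta})$ of the shifts $1\le h\le N$, we have
\[
\Bigl|\sum_{m\le N}\lambda(m)\lambda_{\pi'}(m+h)\Bigr|\le N^{1-\delta/2}.
\]
\end{cor}

\begin{pf}
By Parseval's identity and Theorem \ref{mainthm}, the sum over $h$ of the square of the left side is $O\bigl(N^{2-2\delta}\sum_{m\le2N}|\lambda_{\pi'}(m)|^2\bigr)$. By Rankin--Selberg theory, this is $O(N^{3-2\delta})$.\hfill$\Box$
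\end{pf}

\begin{rem}{\rm
On $GL(n)$, the analogous period recovers the trivial bound at the length $N=q^{n/2}$. Uniformity in $\alpha$ requires the length $N=q^2$. Our argument therefore leaves the cases $n\ge5$ open.}
\end{rem}

\end{document}
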